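# The Hitchin metric is determined by its integrable system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Calabi-type uniqueness theorem for hyperkähler metrics on noncompact integrable systems. It holds in every dimension and assumes no asymptotic model. In particular, among metrics of polynomial growth, the Hitchin metric is determined by its holomorphic symplectic form and Kähler class, up to translation along the fibres. The proof also gives rapid convergence to the semi-flat metric for all semisimple groups, and for wild Higgs bundles of any rank. We deduce that the Nahm transform is a hyperkähler isometry for poles of arbitrary order, ramified or not, with semisimple residues. The key fact is that Aubin's energy between two hyperkähler metrics, computed fibre by fibre, is plurisubharmonic on the base.

## 1. Introduction

Szabó's thesis [Sz1] constructs a Nahm transform for harmonic bundles on $\mathbb P^1$ with logarithmic poles and one double pole. On Higgs bundles, the transform exchanges the two projections of the spectral curve. By analogy with Parseval's theorem, every such transform should be a hyperkähler isometry. Behind this lies a more basic question: is the Hitchin metric determined by the integrable system on which it lives?

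### Previous results

The best results known to me are the following.

* **Isometry.** Szabó [Sz2] proved the isometry property for logarithmic poles and one double pole at infinity.
* **Uniqueness.** In real dimension four there are Torelli theorems [CC, CVZ], together with a classification of ends [SZ, Oz]. In higher dimension there are Liouville theorems for metrics uniformly equivalent to a product model [He]. I know of no theorem characterising a higher-dimensional Hitchin metric by its Kähler class.
* **Asymptotics.** Gaiotto, Moore and Neitzke [GMN] predicted exponential convergence to the semi-flat metric. After [MSWW, DN], this was proved for vector bundles on a compact curve by Fredrickson [Fr] and Mochizuki [Mo2]. With poles, there are results in rank two [FMSW, CL]. Cao's work on the modularity conjecture [Ca] treats the four-dimensional moduli spaces, in several cases with a polynomial rate.

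### Results

Let $(X,\Omega)$ be a connected holomorphic symplectic manifold of complex dimension $2n$. A Kähler form $\omega$ is *hyperkähler* if at each point there is a coframe with
$$\omega=i\sum(\epsilon_j\wedge\bar\epsilon_j+\eta_j\wedge\bar\eta_j),\qquad \Omega=\sum\epsilon_j\wedge\eta_j. \tag{1}$$

An *integrable system* is a holomorphic map $\pi=(b_1,\dots,b_n):X\to\mathbb C^n$ with the following property. Over $B^\circ=\{P\ne0\}$, for some nonzero polynomial $P$, it is a proper surjective submersion with connected Lagrangian fibres. It is *proper in codimension one* if it is a proper map onto $\mathbb C^n\setminus Z$, where $Z$ is empty or closed analytic of codimension at least two.

Call $\omega$ *tempered* if there are positive integers $d_j$ such that
$$|db_j|_\omega\le C\rho^{\,d_j-1},\qquad \rho=1+\sum_k|b_k|^{1/d_k}. \tag{2}$$
Hitchin metrics are tempered, whatever the singularities (Proposition 5.1).

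**Theorem A (uniqueness).** *Let $\pi$ be an integrable system that is proper in codimension one, and let $\omega$ be a tempered hyperkähler form. Let $\omega'$ be another hyperkähler form for $\Omega$, with $[\omega']=[\omega]$ in $H^2(X,\mathbb R)$. Assume one of the following:*

*(a) $|d\pi|_{\omega'}\le C(1+|\pi|)^N$ for some $N$;*

*(b) $\omega'$ is complete, and $|\pi|$ grows at most polynomially in the $\omega'$-distance.*

*Then $\omega'=T^*\omega$ for a holomorphic symplectic automorphism $T$ with $\pi\circ T=\pi$. If $\omega'-\omega$ is $i\partial\bar\partial$-exact, then $\omega'=\omega$.*

Every hyperkähler form has a canonical semi-flat companion $\omega_{\rm sf}=\omega-i\partial\bar\partial\varphi$ over $B^\circ$ (Lemma 2.3). Write $t\cdot u=(t^{d_j}u_j)_j$, and let $P_{\rm top}$ be the part of $P$ of highest weighted degree.

**Theorem B (asymptotics).** *Let $\omega$ be a tempered hyperkähler form on an integrable system, and let $U\subset\{P_{\rm top}\neq0\}$ be a closed ball. There is $c>0$ such that, for large $|t|$ and every $k\geq 0$,*
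$$|\nabla^k(\omega-\omega_{\rm sf})|\le C_k\exp\big(-c|t|/\sqrt{\log|t|}\big)\quad\text{on }\pi^{-1}(t\cdot U).$$
*Norms and derivatives are those of $\omega_{\rm sf}$. If the flat fibres over $t\cdot U'$ have uniformly bounded diameter for a neighbourhood $U'$ of $U$, the bound is $C_ke^{-c|t|}$.*

This gives exponential convergence for $G$-Higgs bundles on a compact curve, for every semisimple $G$. It gives the displayed rate for the wild moduli spaces of §6, in any rank and genus.

**Theorem C (Plancherel theorem).** *Let $X$ be a moduli space of spectral sheaves on a symplectic surface $S$, satisfying hypothesis (H) of §6. Suppose $S$ has two presentations as a modified cotangent bundle, and the parabolic weights are carried by fibre components of both. Then the two Hitchin hyperkähler structures on $X$ coincide.*

Corollary 6.3 applies this to the Nahm transform.

**Scope.** I do not obtain the sharp exponent or the instanton expansion of [GMN]. Theorem C does not cover nilpotent residues. The Nahm transform is defined here through spectral data, as in [Sz1, Ch. 4] and [AS]. I do not extend the thesis's Dirac-operator construction to higher poles.

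**Borrowed ideas.** Correcting the $\partial\bar\partial$-lemma by a translation goes back to [GW, GTZ]. The use of Savin's theorem for collapsing metrics follows Y. Li [Li]. The surfaces of §6 are those of Kontsevich and Soibelman [KS]. The fibre-integral formula in Proposition 6.2 adapts one of Biswas and Schumacher [BS].

## 2. The fibrewise energy

### Conventions

Unless stated otherwise, in §§2–3 the map $\pi:X\to B$ is a proper submersion with connected Lagrangian fibres, and $\omega$ is hyperkähler. We identify real $(1,1)$-forms with Hermitian forms, so that the coframe in (1) is orthonormal.

Each fibre $F$ is a complex torus. Let $\mu$ be its Haar probability measure. Let $\omega_0$ be the flat form in the class of $\omega|_F$, which is the average of $\omega|_F$ under translations. We write $\pi_*$ for fibre integration divided by the constant $V=\int_F\omega^n$.

For $v\in T^{1,0}_bB$, contracting $\Omega$ with a lift of $v$ gives a holomorphic 1-form $\alpha_v$ on the fibre. The map $v\mapsto\alpha_v$ is an isomorphism onto $H^0(F,\Omega^1_F)$.

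The compact group $Sp(n)$ acts transitively on complex Lagrangian subspaces. So in (1) we may assume $TF=\{\epsilon=0\}$. The orthogonal complement $\{\eta=0\}$ is then Lagrangian, and the horizontal lift $v^h$ satisfies
$$|v^h|_\omega=|\alpha_v|_{\omega|_F}. \tag{3}$$
Evaluating on horizontal lifts also gives
$$\pi_*(\Omega\wedge\omega^n)=0. \tag{4}$$

On $F$ we have $|\alpha|^2\omega^n=n\,i\alpha\wedge\bar\alpha\wedge\omega^{n-1}$, whose integral is cohomological. Hence the *special Kähler form* $\kappa$ on $B$ satisfies
$$|v|^2_\kappa:=\frac1V\int_F|v^h|_\omega^2\,\omega^n=|\alpha_v|^2_{\omega_0},\qquad \pi_*\omega^{n+1}=(n+1)\kappa. \tag{5}$$

A holomorphic function $f$ on $B$ has a vertical, translation-invariant Hamiltonian field $H_f$, with $\alpha_v(H_f)=\pm df(v)$. Therefore
$$|H_f|_\omega=|df|_\omega,\qquad |df|^2_\kappa=|H_f|^2_{\omega_0}=\int_F|df|_\omega^2\,d\mu. \tag{6}$$

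### Plurisubharmonicity

Call two hyperkähler structures $(\omega,\Omega)$ and $(\omega',\Omega')$ *comparable* if $\pi$ is Lagrangian for both, they give the same forms $\alpha_v$, and $\omega,\omega'$ are cohomologous on the fibres. They then have the same $\kappa$.

If $\omega'=\omega+i\partial\bar\partial\varphi$, define functions on $B$ by
$$\mathsf E=\frac1{n+1}\sum_{j=0}^n\pi_*(\varphi\,\omega'^j\wedge\omega^{n-j}),\qquad J=\pi_*(\varphi\,\omega^n)-\mathsf E.$$
Thus $J=J(\omega,\omega')$ is Aubin's functional on each fibre. Integration by parts gives
$$J=\sum_{j=0}^{n-1}\frac{n-j}{n+1}\,\pi_*\big(i\partial\varphi\wedge\bar\partial\varphi\wedge\omega'^j\wedge\omega^{n-1-j}\big),$$
$$0\le J\le\pi_*\big(\varphi(\omega^n-\omega'^n)\big)\le\operatorname{osc}_F\varphi. \tag{7}$$
The value of $J$ depends only on $\omega|_F$ and $\omega'|_F$. It vanishes exactly when they agree.

**Proposition 2.1.** *Suppose the two structures are comparable and $\omega'=\omega+i\partial\bar\partial\varphi$. Then $\mathsf E$ is pluriharmonic and $J$ is plurisubharmonic. More precisely,*
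$$i\partial\bar\partial J(v,\bar v)\ \ge\ \frac1V\int_F\sum_j(\lambda_j+\lambda_j^{-1}-2)\,|\alpha_j|^2\,\omega^n. \tag{8}$$
*Here $\lambda_j$ are the eigenvalues of $\omega'|_F$ relative to $\omega|_F$, and $\alpha_j$ are the components of $\alpha=\alpha_v$ in an $\omega$-orthonormal eigenframe.*

*Proof.* By (5), $(n+1)\,i\partial\bar\partial\mathsf E=\pi_*(\omega'^{n+1}-\omega^{n+1})=0$. Therefore
$$i\partial\bar\partial J=\pi_*(\omega'\wedge\omega^n-\omega^{n+1}).$$
Compute in the $\omega$-orthogonal frame formed by $v^h$ and the eigenframe. By (3), the value on $(v,\bar v)$ is the $\omega^n$-average of
$$|v^h|^2_{\omega'}+|\alpha|^2\sum_k\lambda_k-(n+1)|\alpha|^2 .$$
The $\omega'$-horizontal lift is the $\omega'$-shortest lift of $v$. So (3), applied to $\omega'$, gives $|v^h|^2_{\omega'}\ge\sum_j|\alpha_j|^2/\lambda_j$.

Next, for $n\geq 2$,
$$\sum_{j\ne k}|\alpha_j|^2\lambda_k\ \omega^n=n(n-1)\,i\alpha\wedge\bar\alpha\wedge\omega'\wedge\omega^{n-2}.$$
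Since $\alpha$ is closed, the integral is unchanged on replacing $\omega'$ by $\omega$. It therefore equals $(n-1)\int_F|\alpha|^2\omega^n$. This also holds for $n=1$, when the sum is empty. The remaining terms give (8). ∎

### Translations

**Lemma 2.2.** *Let $\pi:X\to B$ be a proper surjective holomorphic map of connected manifolds. Suppose that off a proper analytic subset of $B$ it is a submersion with connected Lagrangian fibres. Let $\omega,\omega'$ be cohomologous hyperkähler forms for $\Omega$. Then there is a holomorphic symplectic automorphism $T$ over $B$ such that $\omega'-T^*\omega$ is $i\partial\bar\partial$-exact over every ball in $B$. It acts on smooth fibres by translations.*

*Proof.* Write $\omega'-\omega=d\gamma$ with $\gamma$ real, so that $\bar\partial\gamma^{0,1}=0$. Over the smooth locus, $\xi\mapsto[\iota_\xi\omega]$ is an isomorphism of holomorphic bundles from vertical vector fields to $R^1\pi_*\mathcal O$. So there is a vertical holomorphic field $\xi$ with $[\iota_\xi\omega]=[\gamma^{0,1}]$ on each smooth fibre.

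Evaluate this equality on $\bar\xi$ and integrate against $\mu$, which kills $\bar\partial$-exact terms. Cauchy–Schwarz gives
$$\int_F|\xi|_\omega^2\,d\mu\le\int_F|\gamma^{0,1}|_\omega^2\,d\mu .$$
The volume form of $X$ is invariant under Hamiltonian flows, so it induces multiples of $\mu$ on the fibres. Thus $\xi$ is locally square-integrable on $X$, and it extends holomorphically across the singular fibres.

By properness, $\xi+\bar\xi$ has a complete flow $T_s$. Put $T=T_1$. Then
$$\omega'-T^*\omega=d\beta,\qquad \beta=\gamma-\int_0^1T_s^*\iota_{\xi+\bar\xi}\,\omega\,ds .$$
The form $\beta^{0,1}$ is $\bar\partial$-closed, and it is exact on every smooth fibre.

For a proper surjective map from a connected Kähler manifold, $R^q\pi_*K_X$ is torsion-free [Ta]. Since $K_X\cong\mathcal O_X$, the section of $R^1\pi_*\mathcal O_X$ defined by $\beta^{0,1}$ vanishes. Over a ball we therefore have $\beta^{0,1}=\bar\partial f$, and $d\beta=i\partial\bar\partial(2\operatorname{Im}f)$.

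It remains to show that $T$ is symplectic. Over the smooth locus $\iota_\xi\Omega=\pi^*\sigma$ for a holomorphic 1-form $\sigma$, so $T^*\Omega=\Omega+\pi^*d\sigma$. Applying (4) to $(T^*\omega,T^*\Omega)$ and to $(\omega',\Omega)$ gives
$$d\sigma=\pi_*\big(\Omega\wedge(\omega'^n-T^*\omega^n)\big)=i\partial\bar\partial\,\pi_*(\Omega\wedge\Psi)$$
locally, with $\Psi$ of type $(n-1,n-1)$. The function $\pi_*(\Omega\wedge\Psi)$ is zero because $\Omega|_F=0$. ∎

### The semi-flat form

We recall the standard model [Fd]. Over a simply connected base, choose a flat basis $A_j,B_j$ of $H_1(F,\mathbb R)$ that is symplectic for $[\omega|_F]$. Define local holomorphic coordinates $a_j$ and a holomorphic matrix $\tau$ by
$$\int_{A_j}\alpha_v=da_j(v),\qquad \int_{B_j}\alpha_v=\sum_k\tau_{jk}\,da_k(v).$$
These 1-forms are closed because $\Omega$ is. By Riemann's relations, $\tau$ is symmetric and $Y=\operatorname{Im}\tau>0$.

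A holomorphic Lagrangian section determines coordinates $w=p+\tau q$, with $p,q$ real, on the universal covers of the fibres. In these coordinates $\Omega=\sum da_j\wedge dw_j$. Put
$$\omega_{\rm s}=\kappa+\sum dp_j\wedge dq_j=2i\sum Y_{jk}\,da_j\wedge d\bar a_k+\frac i2\sum (Y^{-1})_{jk}\,\nu_j\wedge\bar\nu_k, \tag{9}$$
where $\nu=dw-(d\tau)q$. This form is closed and $\Omega=\sum da_j\wedge\nu_j$, so it is hyperkähler. Its horizontal leaves, where $p$ and $q$ are constant, are holomorphic Lagrangian sections.

**Lemma 2.3.** *There is a unique function $\varphi$ such that $\omega_{\rm sf}=\omega-i\partial\bar\partial\varphi$ is flat on the fibres and $\mathsf E=0$ for the pair $(\omega_{\rm sf},\omega)$. The form $\omega_{\rm sf}$ is hyperkähler for $\Omega$. It has the form (9) when any of its horizontal leaves is taken as zero section.*

*Proof.* The two conditions determine $\varphi$ on each fibre, so it suffices to work over a small ball. There $X$ retracts onto a fibre, so $[\omega]=[\omega_{\rm s}]$. Lemma 2.2 gives $\omega=T^*\omega_{\rm s}+i\partial\bar\partial\varphi$. Now subtract from $\varphi$ the pluriharmonic function $\mathsf E$. ∎

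## 3. A local estimate

In this section $c,C$ depend only on $n$. We first show that the defect in (8) controls $J$, with only a logarithmic loss.

**Lemma 3.1.** *Let $(F,\omega_0)$ be a flat torus of diameter at most $1$. Suppose*
$$0<\omega=\omega_0+i\partial\bar\partial\psi\le\Lambda\omega_0,\qquad \int\psi\,d\mu=0,\qquad\Lambda\ge2.$$
*Put $L=\log\Lambda$, $J=J(\omega_0,\omega)$ and $Q=\int\sum_j(\lambda_j+\lambda_j^{-1}-2)\,d\mu$. Then*
$$J\le CL,\qquad J\le CLQ,\qquad \sup|\psi|^{2n+2}\le C\Lambda^{2n}J.$$

*Proof.* Lift to $\mathbb C^n$, with $\omega_0=i\partial\bar\partial|w|^2$ and a minimum of $\psi$ at $0$. Put $M=\operatorname{osc}\psi$. Since $|\Delta\psi|\le C\Lambda$, the interior gradient estimate gives $|\nabla\psi|\le C(M+\Lambda)$.

By plurisubharmonicity, the function
$$m(r)=\sup_{|w|\le r}\big(\psi-\sup\psi+|w|^2\big)$$
is convex in $\log r$. It satisfies $m(1)\ge0$ and $m(2)\le4$. For $r<1$ we obtain
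$$-4\log_2(1/r)\le m(r)\le-M+C(M+\Lambda)r+1 .$$
Taking $r=c/\Lambda$ gives $M\le CL$, and then $|\nabla\psi|\le C\Lambda$. The first claim follows from (7).

The diameter bound gives a uniform Poincaré inequality, so
$$\|\psi\|_2^2\le C\|\nabla\psi\|_2^2\le CJ .$$
Let $s=\sup|\psi|$. Then $|\psi|\ge s/2$ on a ball of radius $cs/\Lambda\le1$. The integral of a nonnegative periodic function over a unit ball is at most $C$ times its mean. Hence $s^2(s/\Lambda)^{2n}\le C\|\psi\|_2^2$, which is the third claim.

For the second claim, put
$$e=\sum\frac{(\lambda_j-1)^2}{\lambda_j},\qquad \ell=\sum(\lambda_j-1),\qquad q=\prod\lambda_j-1-\ell .$$
Then $\int e=Q$ and $\int\ell=\int q=0$. Pointwise,
$$|\ell|\le C(\sqrt e+e),\qquad q\ge-Ce .$$
Indeed, if all $\lambda_j\le2$, then $|q|\le C\sum(\lambda_j-1)^2\le Ce$. Otherwise $e\ge\lambda_{\max}/4$ and $q\ge-1-n\lambda_{\max}$. Since $q$ has mean zero, it follows that $\int|q|\le CQ$.

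Now
$$c\|\nabla\psi\|_2^2=-\int\psi\ell\le C\|\nabla\psi\|_2\sqrt Q+CMQ,$$
so $-\int\psi\ell\le CLQ$. Finally, (7) gives $J\le-\int\psi(\ell+q)\le CLQ$. ∎

We use the following case of Savin's small perturbation theorem [Sa, Thm 1.1]. Let $\hat\omega$ be a Kähler form on the unit ball of $\mathbb C^{2n}$, with given positivity and derivative bounds. There is $\varepsilon>0$, depending only on these bounds, with the following property. If $\hat\omega+i\partial\bar\partial\varphi$ is Kähler with the same volume form and $|\varphi|\le\varepsilon$, then on the half ball $\varphi$ is uniformly bounded in $C^{2,\alpha}$ and
$$\tfrac12\hat\omega\le\hat\omega+i\partial\bar\partial\varphi\le2\hat\omega .$$
Schauder theory then bounds all derivatives of $\varphi$. The equality of volume forms is now a homogeneous linear elliptic equation for $\varphi$ with controlled coefficients. Therefore
$$\|\varphi\|_{C^k(B_{1/4})}\le C_k\sup_{B_1}|\varphi|. \tag{10}$$

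**Theorem 3.2.** *Let $B$ be the unit ball in $\mathbb C^n$, and let $\Lambda\ge2$. Suppose that $|v|_\kappa\ge R|v|$, that the flat fibres have diameter at most $\delta$, and that $\omega|_F\le\Lambda\omega_0$ on every fibre. If $R/\delta\ge C_0(n)(\log\Lambda)^{3/2}$, then over the half ball*
$$\delta^{-2}|\varphi|+\delta^k|\nabla^k(\omega-\omega_{\rm sf})|\le C_ke^{-cR/\delta}.$$

*Proof.* Scale $\omega$ and $\Omega$ so that $\delta=1$.

*Step 1: the potential is small.* Apply (8) to $(\omega_{\rm sf},\omega)$ and sum over a $\kappa$-orthonormal basis. By (5), the corresponding forms $\alpha_v$ are $\omega_0$-orthonormal. Thus $\operatorname{tr}_\kappa i\partial\bar\partial J\ge Q$. Since $J$ is plurisubharmonic, Lemma 3.1 gives
$$\Delta J\ge m^2J,\qquad 0\le J\le CL,\qquad m=cR/\sqrt L .$$
On a cube of fixed size, with centred real coordinates $x_j$, compare $J$ with a multiple of $\sum_j\cosh(mx_j)$. The maximum principle gives $J\le CLe^{-cR/\sqrt L}$ on $B_{7/8}$.

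Because $\mathsf E=0$, the $\mu$-mean of $\varphi$ on each fibre is $J$. The third inequality of Lemma 3.1 therefore yields
$$|\varphi|\le C\Lambda^2e^{-cR/\sqrt L}\quad\text{over }B_{7/8}. \tag{11}$$
The right side is as small as we wish if $C_0$ is large.

*Step 2: uniform charts.* Fix a point of $X$ over $z_0\in B_{3/4}$. Choose the real symplectic basis so that $\tau(z_0)=i\cdot\mathrm{Id}$.

For each real vector $x\neq 0$, the function $x^TYx$ is positive and pluriharmonic. Harnack's inequality gives $C^{-1}\le Y\le C$ on $B_{1/8}(z_0)$. Hence $|da(v)|\ge cR|v|$ there. By lifting radial paths, the inverse of $a$ extends to the ball of radius $cR/8$ about $a(z_0)$. For $C_0$ large, interior estimates now bound all derivatives of $\tau$ on $\{|a-a(z_0)|\le1\}$.

Take the horizontal leaf through our point as zero section. In the immersed chart $\{|a-a(z_0)|^2+|w|^2<1\}$, formula (9) shows that $\omega_{\rm sf}$ is uniformly positive, with all derivatives bounded.

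*Step 3: improvement.* The forms $\omega$ and $\omega_{\rm sf}$ have the same volume form, by (1). So (11) and Savin's theorem give $\omega\le2\omega_{\rm sf}$ over $B_{3/4}$. Repeat Step 1 on this ball with $\Lambda=2$. We get $|\varphi|\le Ce^{-cR}$ over $B_{5/8}$, and (10) finishes the proof. ∎

## 4. Proofs of Theorems A and B

Let $\omega$ be tempered, and let $U\subset\{P_{\rm top}\ne0\}$ be a closed ball. There is $t_0>1$ such that $t\cdot U\subset B^\circ$ for $|t|\ge t_0$. We use $u\in U$ as a coordinate on $t\cdot U$. The exponent $N$ may increase from line to line.

**Lemma 4.1.** *Over $t\cdot U$, for large $|t|$, the flat fibres have diameter at most $C\sqrt{\log|t|}$, and*
$$c|t|^2|du|^2\le\kappa\le|t|^N|db|^2 .$$

*Proof.* By (2) and (6), $|db_j|_\kappa\le C|t|^{d_j-1}$. This is the lower bound.

Write $t=t_0e^s$, and fix a symplectic basis over $\{\operatorname{Re}s>0\}\times U$. If $h$ is positive and harmonic on the half-plane, then both $h(s)/h(1)$ and its inverse are at most $|s+1|^2/\operatorname{Re}s$. Applying this to $x^TYx$ gives
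$$Y\le C|s|^2\ \text{ for }\operatorname{Re}s\ge1,\qquad Y^{-1}\le C\operatorname{Re}s\ \text{ for }\operatorname{Re}s\ge2,\ |\operatorname{Im}s|\le\pi .$$
This strip covers all large $t$. On it the squared flat lengths of the $A_j$ are $O(\log|t|)$, by (9). The basis $(B_j,-A_j)$ gives the same bound for the $B_j$. Generators of the lattice are fixed combinations of these cycles, so the diameter bound follows.

Let $M=(\partial a_j/\partial b_k)$, an invertible holomorphic matrix. In the coordinates $b$ we have $\det\kappa=|\det M|^2\det(2Y)$. By the bounds already proved,
$$\log|\det M|^2+N\operatorname{Re}s+2n\log|s|+C$$
is positive and harmonic on $\{\operatorname{Re}s>1\}$ for suitable $N,C$. By Harnack's inequality it is $O(\operatorname{Re}s)$ on the strip. So $\det\kappa$ is polynomially bounded. Together with the lower bound on its eigenvalues, this bounds $\kappa$. ∎

**Lemma 4.2.** *Let $(\omega',\Omega')$ be comparable with $(\omega,\Omega)$ over $B^\circ$, and suppose it satisfies (a) or (b) of Theorem A. Then $\omega'|_F\le|t|^N\omega_0$ over $t\cdot U$ for large $|t|$.*

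*Proof.* Let $\Lambda\ge2$ be the least constant with $\omega'|_F\le\Lambda\omega_0$ on a given fibre. By (6) and Lemma 4.1,
$$\Lambda\le 2+|t|^N\sup_F|d\pi|^2_{\omega'}. \tag{12}$$
This settles case (a).

In case (b), let $r$ be the $\omega'$-distance from a fixed point. The metric is Ricci-flat and the $b_j$ are harmonic. The Cheng–Yau gradient estimate on unit balls gives $|d\pi|_{\omega'}\le C(1+r)^N$. It remains to bound $r$ on $F$.

Horizontal transport preserves $\omega'|_F$, because $\omega'$ is closed. By (5) and Cauchy–Schwarz, the average $\pi_*(r\,\omega'^n)$ is therefore uniformly Lipschitz for $\kappa$. By Lemma 4.1 it is at most $|t|^N$.

We claim that $\operatorname{osc}_Fr\le C\delta\log\Lambda$, where $\delta$ is the flat diameter. Scale so that $\delta=1$, and lift to $\mathbb C^n$. The Euclidean gradient satisfies $|\nabla r|^2\le C\operatorname{tr}_{\omega_0}\omega'$. By Lelong's monotonicity formula, the mean of this trace on any ball of radius $s\le2$ is at most $Cs^{-2}$.

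The Poincaré inequality now shows that the means of $r$ on a ball of radius $s\le 2$ and on a sub-ball of radius $s/2$ differ by at most $C$. On a ball of radius $\Lambda^{-1/2}$, the oscillation of $r$ is at most $C$. Summing over dyadic scales proves the claim.

Thus (12) gives $\Lambda\le|t|^N(1+\log\Lambda)^N$, and $\Lambda$ is polynomially bounded. ∎

**Proof of Theorem B.** Apply Lemmas 4.1 and 4.2 to a slightly larger ball, with $\omega'=\omega$. Theorem 3.2 applies on finitely many balls whose halves cover $U$, with
$$R=c|t|,\qquad\delta=C\sqrt{\log|t|},\qquad\Lambda=|t|^N .$$
Its hypothesis holds for large $|t|$. If the diameters are bounded, take $\delta$ constant. ∎

The same argument applies to any $\omega'$ as in Lemma 4.2. In particular, its potential from Lemma 2.3 tends to zero uniformly over $t\cdot U$.

**Proposition 4.3.** *Suppose $\pi$ is proper in codimension one, $\omega$ is tempered, and $(\omega',\Omega')$ is as in Lemma 4.2. If $\omega'-\omega$ is $i\partial\bar\partial$-exact near every fibre, then $\omega'=\omega$ and $\Omega'=\Omega$.*

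*Proof.* The function $J=J(\omega,\omega')$ is globally defined on $B^\circ$, and plurisubharmonic by Proposition 2.1. By (7) and properness, it is locally bounded near each point of $\mathbb C^n\setminus Z$. It therefore extends plurisubharmonically to $\mathbb C^n\setminus Z$. It then extends across $Z$, which has codimension at least two.

Fix $u$ with $P(u)P_{\rm top}(u)\ne0$. On a smooth fibre, $\omega'-\omega=i\partial\bar\partial(\varphi'-\varphi)$, where $\varphi,\varphi'$ are the potentials of Lemma 2.3. These tend to zero over $t\cdot u$, so (7) gives $J(t\cdot u)\to0$ as $|t|\to\infty$. But $t\mapsto J(t\cdot u)$ is subharmonic on $\mathbb C$. The maximum principle gives $J(u)=0$.

Hence $J=0$ on $B^\circ$. Any local potential for $\omega'-\omega$ is then constant on smooth fibres. It equals $\mathsf E$, which is pluriharmonic. So $\omega'=\omega$ over $B^\circ$, and hence everywhere.

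Finally, $\Omega$ and $\Omega'$ agree when one argument is vertical, and both vanish on the common horizontal spaces. ∎

**Proof of Theorem A.** Take $T$ from Lemma 2.2. The form $T^*\omega$ is hyperkähler for $\Omega$, and it is tempered because $\pi\circ T=\pi$. Apply Proposition 4.3 to $T^*\omega$ and $\omega'$. For the last assertion, apply it to $\omega$ and $\omega'$. ∎

## 5. Hitchin metrics are tempered

**Proposition 5.1.** *Let $X$ be a moduli space of solutions of Hitchin's equations on a curve, with its $L^2$ hyperkähler metric. The group is $GL_r$ or semisimple, and singularities of any kind are allowed. Suppose the Hitchin map is an integrable system over an affine space $\mathbb A$ of characteristic polynomials. Then the metric is tempered in suitable affine coordinates.*

*Proof.* Fix concentric coordinate discs $\Delta_1\Subset\Delta_2\Subset\Delta_3$ whose closures avoid the singularities. Write the Higgs field as $\theta=\Phi\,dz$. Let $p_j$ be the basic invariant polynomials, of degrees $m_j$.

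The values $p_j(\Phi(z))$, for $z\in\Delta_1$, are affine functions that separate the points of $\mathbb A$. Choose coordinates $b_k$ among them, taking as many independent ones as possible in each degree, from the lowest degree up. Let $d_k$ be the degree of $b_k$.

By analytic continuation, $p_j(\Phi(z))$ is an affine function of those $b_k$ with $d_k\le m_j$, for all $z\in\overline{\Delta_3}$. Hence $|p_j(\Phi)|\le C\rho^{m_j}$ on $\Delta_3$. The eigenvalues of $\Phi$, in the standard or adjoint representation, are therefore $O(\rho)$.

Simpson's estimate ([Si, Lemma 2.7]; see also [Mo1, §2]) says that if the eigenvalues of a harmonic bundle are bounded by $M$ on a disc, then $|\Phi|_h\le C(1+M)$ on a smaller disc. So $|\Phi|_h\le C\rho$ on $\Delta_2$.

Let $(\dot A,\dot\Phi)$ be the harmonic representative of a tangent vector. The variation of $p_j(\Phi)$ is holomorphic in $z$ and is bounded by $C\rho^{m_j-1}|\dot\Phi|_h$. The mean value inequality gives
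$$|\dot b_k|\le C\rho^{d_k-1}\|\dot\Phi\|_{L^2(\Delta_2)} .$$
This implies (2). ∎

**Compact curves.** Let $G$ be semisimple, and let the curve be compact of genus at least two. The smooth locus of each component of the moduli space of $G$-Higgs bundles is an integrable system [Fa, DP]. Scaling the Higgs field identifies the fibres over $u$ and $t\cdot u$, together with their Kähler classes. So Theorem B holds with rate $e^{-c|t|}$.

On the component containing the Hitchin section, $\omega_{\rm sf}$ is the usual semi-flat form. To see this, compose the Chevalley involution with $\theta\mapsto-\theta$. The resulting involution preserves $\omega$ and $\pi$, and hence $\omega_{\rm sf}$. It reverses $\Omega$, and hence the Hamiltonian fields. It fixes the Hitchin section pointwise [Hi2], so that section is orthogonal to the fibres.

Theorem A applies whenever the moduli space is smooth. In Hitchin's original case of rank two, odd degree and fixed determinant, the second Betti number is $1$ [Hi1]. Every Kähler class is then obtained, with $\Omega$ fixed, by rescaling both the metric and the Higgs field. We conclude:

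**Corollary 5.2.** *On Hitchin's rank-two, odd-degree, fixed-determinant moduli space $(X,\Omega)$, every complete hyperkähler metric for which the Hamiltonians have polynomial growth is isometric to a constant multiple of the Hitchin metric.*

## 6. The Plancherel theorem

### Presentations

Let $(S,\sigma)$ be a smooth quasi-projective surface with an algebraic symplectic form. A *presentation* of $S$ consists of:

* a surjective morphism $x:S\to\Gamma$ to a smooth projective curve, whose reduced fibres are disjoint unions of affine lines;
* an algebraic symplectic isomorphism $x^{-1}(\Gamma\setminus D)\cong T^*(\Gamma\setminus D)$ over $\Gamma\setminus D$, for a finite set $D$.

Let $E$ be a line of multiplicity $e$ in the fibre over $p$, and let $z$ be a coordinate at $p$. Near $E$ write $z=\zeta^e$, and write the Liouville form as $g\,d\zeta$. Since $dg\wedge d\zeta=\sigma$ is holomorphic, the polar part of $g$ depends only on $\zeta$. So the Liouville form is
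$$\vartheta_E+\eta\,d\zeta,\qquad\vartheta_E=\sum_{j=1}^{l}c_j\zeta^{-j}d\zeta,\qquad\sigma=d\eta\wedge d\zeta. \tag{13}$$
Here $\eta$ restricts to an étale algebraic function on $E$, that is, an affine coordinate.

We call $\vartheta_E$ the *polar type* of $E$. Polar types over $p$ and their Galois conjugates are all distinct, since the identification with $T^*(\Gamma\setminus D)$ is injective. Conversely, any finite collection of polar types comes from such a surface, obtained by blowing up a ruled surface [KS, §8.3]; see also [DDP].

### Sheaves and Higgs bundles

Fix real weights $w_E$ on finitely many lines in fibres, and enlarge $D$ to contain their images. Other lines have weight zero. For a pure one-dimensional sheaf $\mathcal L$ with compact Fitting support $\Sigma$, put
$$\chi_w(\mathcal L)=\chi(\mathcal L)+\sum_Ew_E\,\Sigma\cdot E .$$
Call $\mathcal L$ *stable* if $\chi_w(\mathcal L)=0$ and $\chi_w<0$ on nonzero proper subsheaves. Semistability is defined with $\le$.

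> **(H)** $X$ is a connected component of the moduli space of stable sheaves. There are no strictly semistable sheaves with its numerical invariants, and $X$ contains a line bundle on a smooth connected curve $\Sigma_0$ of genus $n\ge1$.

By Mukai's deformation theory [Mu], $X$ is smooth of dimension $2n$. Its definition does not involve the presentation.

A presentation turns $\mathcal L$ into the Higgs bundle $\mathcal E=x_*\mathcal L\otimes K_\Gamma^{-1/2}$, where $\theta$ is multiplication by the Liouville form. Near $p$, it is the direct sum over $E$ of the pushforwards under $z=\zeta^e$ of bundles $W_E=\zeta_*\mathcal L$. These satisfy
$$\theta|_{W_E}=\vartheta_E\cdot\mathrm{Id}+\text{holomorphic},\qquad W_E|_{\zeta=0}=H^0(\mathcal L|_E).$$
Conversely, (13) recovers $\mathcal L$ from any Higgs bundle of this local form.

A *model metric* $k$ on $\mathcal E$ is one that near $D$ is the orthogonal sum of the pushforwards of $|\zeta|^{2a_E}k_E$. Here $k_E$ is a smooth metric on $W_E$, and
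$$a_E=w_E-\tfrac{e-1}2 .$$
Each frame vector of $W_E$ contributes parabolic weights $(a_E+j)/e$, for $0\le j<e$. These sum to $w_E$. So the parabolic degree equals $\chi_w$, also for subobjects, and the two notions of stability agree.

Thus $X$ is a component of a moduli space of stable wild Higgs bundles with semisimple residues, with one weight for each polar type.

### The analytic input

Choose a cyclic cover $\tilde\Gamma\to\Gamma$ whose degree $m$ is divisible by all multiplicities $e$. Take it totally ramified over $D$ and at least one further point.

Near a puncture upstairs, with coordinate $\tilde z$, replace the pullback of each summand of $\mathcal E$ by the sum of the $e$ conjugate pullbacks of $W_E$. This gives a Higgs bundle $\tilde{\mathcal E}$ with diagonal polar parts. On each block, $k$ is $|\tilde z|^{2ma_E/e}$ times a smooth metric.

This parabolic pullback is polystable. It is also simple, because twisting by a nontrivial character of the deck group changes the weights at the extra branch point. So it is stable, and $X$ is a component of the fixed locus of the deck group in a Biquard–Boalch moduli space. We use the following facts from [BB, §§2–7].

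1. The $L^2$ metric is hyperkähler, and $\Omega$ is the trace pairing between variations of $\theta$ and of $\bar\partial$.
2. The harmonic metric is $h=ke^s$, with $s$ in the Banach algebra $\mathfrak B=L^{2,2}_{-2+\varepsilon}$. The norm of $\mathfrak B$ controls $\sup|s|$, $\|\nabla s\|_{L^2}$, $\|[\theta,s]\|_{L^2}$ and $\|\nabla^2s\|_{L^1}$.
3. The linearised equation for $s$ is invertible modulo scalars.

In a holomorphic family, the bundles can locally be identified with a fixed smooth bundle, holomorphically in the parameter. To do so, patch local holomorphic identifications by a partition of unity on the curve, using block-diagonal ones near the punctures. The implicit function theorem then shows that $s$, normalised by $\int\operatorname{tr}s=0$, is a smooth $\mathfrak B$-valued function of the parameter.

We normalise the metric by $\|(\dot A,\dot\Phi)\|^2=\int_\Gamma(|\dot A_{\bar z}|^2+|\dot\Phi|^2)\,i\,dz\wedge d\bar z$.

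### The integrable system

**Lemma 6.1.** *The Hitchin map of $X$ is a proper integrable system over an affine space $\mathbb A$. The space $\mathbb A$, the map to it, and the forms $\alpha_v$ do not depend on the presentation.*

*Proof.* Let $\mathbb A$ be the affine space of rational functions $f$ on $S$ with $\operatorname{div}f+\Sigma_0\ge0$ that tend to $1$ at infinity.

Complete $x$ to a $\mathbb P^1$-fibration $\bar S\to\Gamma$, with $\bar S$ smooth and projective. The boundary $\bar S\setminus S$ is connected. Indeed, it contains the section at infinity, the fibres are connected, and the closure of each line $E$ adds only one point.

For $\mathcal L\in X$, put $f=\det(y-\theta)/\det(y-\theta_0)$. Here $y$ is the tautological form and $\theta_0$ corresponds to $\Sigma_0$. The divisor $\operatorname{div}f-(\Sigma-\Sigma_0)$ is supported in fibres. It has degree zero on every fibre component, since $X$ is connected. By Zariski's lemma it is a rational combination of full fibres. It vanishes because $f=1$ on the section at infinity.

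Thus $f$ is regular near the connected boundary, and equals $1$ on it. So $f$ is the unique element of $\mathbb A$ with divisor $\Sigma-\Sigma_0$. This defines $\pi:X\to\mathbb A$ without reference to $x$. The characteristic polynomial is an affine function of $f$.

The moduli space of twisted semistable sheaves on $\bar S$ is projective [Yo]. By (H), the weights can be made rational without changing the stable objects in question. Hence $\pi$ is proper.

Taking polar parts along $\Sigma_0$ embeds the direction space of $\mathbb A$ in $H^0(\Sigma_0,K_{\Sigma_0})$. So $\dim\mathbb A\le n$. The fibre over a smooth connected curve is a component of its Picard variety, of dimension $n$. Since $\dim X=2n$, we get $\dim\mathbb A=n$, and $\pi$ is onto.

At a smooth $\Sigma$, represent a vertical tangent vector by a $(0,1)$-form $\beta$ on $\Sigma$ that vanishes near the preimages of $D$ and of the branch points. It corresponds to $(\dot A,\dot\theta)=(x_*\beta,0)$.

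For any other tangent vector, the diagonal entries of $\dot\theta$ in an eigenbasis of $\theta$ are the variations of the eigenvalues. Together they form the 1-form $\iota_\nu\sigma|_\Sigma$, where $\nu$ is the normal variation of $\Sigma$. The trace pairing of the two vectors is therefore a universal constant times
$$\int_\Sigma\iota_\nu\sigma\wedge\beta .$$
So the fibres are Lagrangian, and $\alpha_v$ is independent of $x$. ∎

### The Kähler class

**Proposition 6.2.** *Consider a holomorphic family of sheaves in $X$, restricted to a relatively compact open set $U$ of its parameter manifold. Modulo $i\partial\bar\partial$-exact forms on $U$,*
$$-\frac{\omega}{4\pi^2}\ \equiv\ c_1\big(\det H^\bullet(S,\mathcal L)\big)+\sum_Ew_E\,c_1\big(H^0(\mathcal L|_E)\big). \tag{14}$$

*Proof.* Potentials may be distributions, since a distribution with smooth $i\partial\bar\partial$ is smooth.

*Step 1: $-\omega/4\pi^2\equiv\int_\Gamma\operatorname{ch}_2(h)$.* Let $F_h$ be the Chern curvature of $h$ on $(\Gamma\setminus D)\times U$, and let $u$ be a coordinate on a disc in $U$. Hitchin's equation is $F_{z\bar z}+[\Phi,\Phi^*]=0$.

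The pair $(F_{u\bar z},\nabla_u\Phi)$ differs from the derivative of the family by the infinitesimal gauge transformation $h^{-1}\partial_uh\in\mathfrak B$. Differentiating Hitchin's equation gives
$$\nabla_zF_{u\bar z}+[\nabla_u\Phi,\Phi^*]=0,$$
so this pair is the harmonic representative. Moreover,
$$\partial_u\partial_{\bar u}|\Phi|^2=|\nabla_u\Phi|^2-\operatorname{tr}(F_{u\bar u}[\Phi,\Phi^*])=|\nabla_u\Phi|^2+\operatorname{tr}(F_{u\bar u}F_{z\bar z}).$$
Hence
$$|F_{u\bar z}|^2+|\nabla_u\Phi|^2=\partial_u\partial_{\bar u}|\Phi|^2-\operatorname{tr}(F_{z\bar z}F_{u\bar u}-F_{z\bar u}F_{u\bar z}). \tag{15}$$
The last trace is the coefficient of $4\pi^2\operatorname{ch}_2(h)$.

To integrate (15), we regularise $|\theta|_h^2$. Near a puncture upstairs write $\theta=\vartheta+\theta_1$. Here $\vartheta$ is fixed and scalar on each block, and $\theta_1$ is holomorphic and block-diagonal. Then
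$$|\theta|_k^2-|\theta_1|_k^2=|\vartheta|^2+2\operatorname{Re}\langle\theta_1,\vartheta\rangle$$
is pluriharmonic in $u$. We may subtract it, multiplied by a cutoff in $\tilde z$, without changing (15).

The function $t\mapsto|\theta|^2_{ke^{ts}}$ has bounded derivative at $0$, because $[\theta,\theta^{*k}]=[\theta_1,\theta_1^{*k}]$. Its second derivative is $|[s,\theta]|^2_{ke^{ts}}$. So $|\theta|_h^2-|\theta|_k^2$ is integrable, locally uniformly in $u$. Integrating (15) over the curve proves Step 1.

*Step 2: $h$ may be replaced by $k$.* Away from the punctures, the Bott–Chern formula expresses $\operatorname{ch}_2(h)-\operatorname{ch}_2(k)$ as a constant multiple of $\partial\bar\partial\Psi$, where
$$\Psi=\int_0^1\operatorname{tr}(sF_{ke^{ts}})\,dt .$$
Since $s$ is smooth with values in $\mathfrak B$, the components of $\Psi$ with zero, one and two differentials along the curve lie in $L^\infty$, $L^2$ and $L^1$ respectively.

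Choose logarithmic cutoffs $\chi_j\to1$ that vanish near the punctures, with $\|d\chi_j\|_{L^2}\to0$ and $\|\partial\bar\partial\chi_j\|_{L^1}\to0$. Pair $\chi_j\,\partial\bar\partial\Psi$ with a test form on $U$ and integrate by parts. The terms containing derivatives of $\chi_j$ tend to zero. Thus $\int_\Gamma\partial\bar\partial\Psi=\partial\bar\partial\int_\Gamma\Psi$.

*Step 3: the model metric.* For a holomorphic bundle $\mathcal V$ on the product of a compact curve with $U$, put $\ell(\mathcal V)=\int\operatorname{ch}_2(\mathcal V)$, using any smooth metric. The curvature formula for the Quillen metric [BGS] gives
$$\ell(\mathcal V)\equiv c_1\big(\det H^\bullet(\mathcal V\otimes K^{1/2})\big).$$
In particular, $\ell(\mathcal E)$ is the first term on the right of (14). Put $c_E=c_1(W_E|_{\zeta=0})$.

The quotient of $\tilde{\mathcal E}$ by the pullback of $\mathcal E$ is filtered by copies of the bundles $W_E|_{\zeta=0}$. The Vandermonde determinant of the $e$ conjugates of $\zeta=\tilde z^{m/e}$ shows that there are $m(e-1)/2$ copies for each $E$. Therefore
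$$\ell(\tilde{\mathcal E})\equiv m\,\ell(\mathcal E)+m\sum_E\tfrac{e-1}2\,c_E .$$
By the Poincaré–Lelong formula, multiplying a smooth metric on a block by $|\tilde z|^{2b}$ near the puncture changes $\int\operatorname{ch}_2$ by $b\,c_E$. There are $e$ blocks for each $E$, with $b=ma_E/e$. Dividing by $m$, we obtain
$$\int_\Gamma\operatorname{ch}_2(k)\equiv\ell(\mathcal E)+\sum_E\Big(\tfrac{e-1}2+a_E\Big)c_E .$$
The coefficient of $c_E$ is $w_E$, which proves (14). ∎

**Proof of Theorem C.** Let $(\omega,\Omega)$ and $(\omega',\Omega')$ come from the two presentations. A universal sheaf exists after pullback to a projective bundle over $X$. The right side of (14) does not involve the presentation. So the pullback of $\omega'-\omega$ is $i\partial\bar\partial$-exact over a neighbourhood of each fibre of $\pi$. Its potential is pluriharmonic, hence constant, on the projective spaces, and so it descends to $X$.

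By Lemma 6.1 the two structures are comparable. By Proposition 5.1 each is tempered in some affine coordinates on the same space $\mathbb A$. In particular $\omega'$ satisfies (a). Proposition 4.3 gives $\omega'=\omega$ and $\Omega'=\Omega$. ∎

### The Nahm transform

Take $\Gamma=\mathbb P^1$ with affine coordinate $x$. Include the zero polar type at each finite puncture, possibly with multiplicity zero. Then $S$ contains $T^*\mathbb A^1=\mathbb C^2$, with Liouville form $y\,dx$.

**Corollary 6.3.** *Assume (H) and the following two conditions:*

1. *at finite points, the zero polar type has weight zero;*
2. *at infinity, no polar type equals $y_0\,dx$ with $y_0$ constant.*

*Then $y:S\to\mathbb P^1$ is a presentation, with Liouville form $-x\,dy$. The Nahm transform*
$$\big(x_*\mathcal L\otimes\mathcal O(1),\ y\,dx\big)\longmapsto\big(y_*\mathcal L\otimes\mathcal O(1),\ -x\,dy\big)$$
*is a hyperkähler isometry. The number, orders and ramification of the poles are arbitrary.*

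*Proof.* Apply (13) along each line $E\subset S\setminus\mathbb C^2$. Over a finite point we have $\vartheta_E\ne0$, so $1/y$ is a positive power of $\zeta$ times a unit.

At infinity we have $x=\zeta^{-e}$. The same conclusion holds if $\vartheta_E$ has a pole of order greater than $e+1$. Otherwise $y$ takes a constant value $y_0$ on $E$. Then $\vartheta_E-y_0\,dx\ne0$ by condition 2, so $y-y_0$ is a positive power of $\zeta$ times a unit.

Thus $y$ is a morphism whose reduced fibres are disjoint unions of affine lines. It is surjective because it is nonconstant on $\Sigma_0$. Also $d(-x\,dy)=d(y\,dx)$, so $y$ is a presentation. By condition 1, every line of nonzero weight lies in a fibre of $y$. Theorem C applies. ∎

Both conditions are among the hypotheses of [Sz1]. For logarithmic poles and one double pole at infinity, this map is the transform described in Chapter 4 of the thesis, with $x=z$ and $y=\xi/2$.
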